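\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,geometry,enumerate,hyperref}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\def\RR{\mathbb{R}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Circle symmetry of noncompact three-dimensional ancient Ricci flows with unbounded Nash entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete noncompact three-dimensional ancient Ricci flow with bounded positive sectional curvature is invariant under a circle action. Neither noncollapsing nor self-similarity is assumed. If the Nash entropy is bounded, the flow is the Bryant soliton by a theorem of Brendle. In the remaining case we show that the flow is asymptotic at time $-\infty$ to a flat $\RR^2\times S^1$, and that the rotation of this circle extends to a Killing field. This extends the circle symmetry in Lai's theorem on steady solitons to ancient flows. As a consequence, the volume growth is at most quadratic.
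\end{abstract}

\section{Introduction}

Chan, Ma, and Zhang \cite{CMZ21} showed that a lower bound for the Nash entropy of an ancient Ricci flow yields a uniform Sobolev inequality. For flows with bounded nonnegative curvature operator, such a bound is equivalent to $\kappa$-noncollapsing at all scales \cite{MZ21}. In dimension three the noncollapsed flows were classified by Brendle \cite{Bre20} and by Brendle, Daskalopoulos, and \v Se\v sum \cite{BDS21}. The recent progress in higher dimensions, such as \cite{BL26,Den26,Fan26}, also concerns noncollapsed flows.

Much less is known when the entropy is unbounded, even in dimension three. Lai \cite{Lai24} constructed collapsed steady solitons with positive curvature, the flying wings. The last theorem of \cite{CMZ21}, a quadratic volume estimate, was designed to cover them. Lai \cite{Lai25} later proved that all three-dimensional steady gradient solitons are $O(2)$-symmetric, by a detailed study of the soliton at spatial infinity. One should not expect solitons to be the only examples: mean curvature flow has many collapsed noncompact convex ancient solutions which do not translate \cite{BLT22}. To our knowledge, no symmetry theorem was available for general collapsed ancient Ricci flows.

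In this article we prove one in the noncompact case. Let $(M^3,g(t))_{t\in(-\infty,0]}$ be a complete connected ancient Ricci flow. As in \cite{CMZ21}, we assume that
\begin{equation}\label{bdd}
\sup_{M\times[t_1,t_2]}|{\Rm}|<\infty\quad\text{ for all }\quad-\infty<t_1\le t_2\le0.
\end{equation}
We write $p_\tau$ for a minimum point, at time $-\tau$, of Perelman's reduced distance based at a fixed point $(p,0)$. Our main result is the following.

\begin{Theorem}\label{main}
Suppose that $M$ is noncompact and that $g(t)$ satisfies \eqref{bdd} and has positive sectional curvature. Then there is a nontrivial circle action on $M$ which is isometric for every $g(t)$. More precisely, exactly one of the following holds.
\begin{enumerate}[(1)]
\item The flow is $\kappa$-noncollapsed for some $\kappa>0$, and it is the Bryant soliton.
\item There is a number $L_\infty\in(0,\infty)$ such that $(M,g(-\tau),p_\tau)$ converges smoothly to the flat manifold $\RR^2\times(\RR/L_\infty\mathbb Z)$ as $\tau\to\infty$. There is a nonzero time-independent vector field $V$ which is Killing for every $g(t)$, satisfies $|V|\le1$, and whose flow has period $L_\infty$.
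\end{enumerate}
\end{Theorem}

That a noncollapsed flow is the Bryant soliton is Brendle's theorem \cite{Bre20}. What is new is that (2) holds in every other case. The finiteness of $L_\infty$ is a Ricci flow analogue of Wang's theorem \cite{Wan11} that a convex ancient mean curvature flow is either entire or contained in a slab.

Three-dimensional ancient flows automatically have nonnegative sectional curvature, so the curvature assumption can be dropped.

\begin{Corollary}\label{all}
Let $(M^3,g(t))_{t\le0}$ be any complete noncompact ancient Ricci flow satisfying \eqref{bdd}. Then its universal cover carries a nonzero vector field which is Killing for every $g(t)$.
\end{Corollary}

As an application, the upper bound in \cite[Theorem 1.4]{CMZ21} extends from steady solitons to ancient flows, at all radii and with an explicit constant.

\begin{Theorem}\label{vol}
In case (2) of Theorem \ref{main}, we have
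\[
|B_t(o,r)|\le\pi L_\infty r^2\quad\text{ for all }\quad o\in M,\ t\le0,\ r>0.
\]
\end{Theorem}

We do not treat compact collapsed flows, and we do not prove that the circle action extends to an $O(2)$-action.

The proof has three parts.
\begin{itemize}
\item Convexity forces every collapsed region of bounded curvature to be almost a flat $\RR^2\times S^1$.
\item A barrier built from the reduced distance improves this to superpolynomial flatness, uniformly in the base point. This produces $L_\infty$ and a vector field $V$ along the short loops.
\item If $\mathcal L_Vg\ne0$, then some limit of the flow moves by the diffeomorphisms generated by $V$. This is impossible because the orbits of $V$ almost close up.
\end{itemize}

Several of the tools are borrowed. Constructing Killing fields with the vector heat equation and the Anderson--Chow estimate \cite{AC05} is Brendle's method \cite{Bre20}, and Lai \cite{Lai25} also uses it. Passing to a limit in which the Anderson--Chow quotient attains its maximum follows Bamler and Kleiner \cite{BK22}. The use of Busemann functions on collapsing sequences goes back to Hamilton's injectivity radius estimate; see \cite{CKL02,CGL06}. We use none of the results of \cite{Lai25}.

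\section{Proof of Theorem 1.1}

Let $(M,g(t))$ be as in Theorem \ref{main}, and write $\Box=\partial_t-\Delta$. By Hamilton's Harnack inequality \cite{Ham93}, $R$ is nondecreasing in $t$, so after scaling we may assume that $R\le1$. Since $0<\Ric\le\frac R2g$, distances are nonincreasing in $t$, and
\[
\Box R=2|{\Ric}|^2\le R^2.
\]
By Gromoll and Meyer \cite{GM69} (see also \cite[Appendix B]{CK04}), $M$ is diffeomorphic to $\RR^3$, and each $g(t)$ has no closed geodesic and has injectivity radius at least $\pi$.

Given a base point $(x,t_0)$, we use $\tau=t_0-t$ as the time parameter. Let $\ell$ be the reduced distance and $\nu_\tau$ the conjugate heat kernel measure based at $(x,t_0)$, and put
\[
u=1+\ell.
\]
We choose a minimum point $p_\tau$ of $\ell(\cdot,\tau)$ and call it the \emph{center}. It satisfies $\ell(p_\tau,\tau)\le\frac32$. \emph{No constant below depends on the base point.} We recall Perelman's estimates \cite[\S7]{Per02} (see \cite[Chapters 7 and 9]{MT07}), which do not require noncollapsing:
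\begin{equation}\label{ell}
\begin{gathered}
|\nabla\ell|^2+R\le\frac{3\ell}\tau,\qquad|\partial_\tau\ell|\le\frac{2\ell}\tau,\qquad\Box\ell\ge\frac{\ell-3/2}\tau,\\
d_\tau(y,y')^2\le C\tau\big(u(y,\tau)+u(y',\tau)\big).
\end{gathered}
\end{equation}
The third inequality holds in the barrier sense. It follows that $\sqrt u$ is $\tau^{-1/2}$-Lipschitz, and that
\begin{equation}\label{sublevel}
\{u(\cdot,\tau')\le A\}\subset B_\tau(p_\tau,C\sqrt{A\tau})\quad\text{ for all }\quad\tau'\in[\tau,2\tau],\ A\ge1.
\end{equation}

\begin{Lemma}\label{barrier}
\begin{enumerate}[(1)]
\item The function $\beta=\tau^{-1/3}e^{u/6}$ satisfies $\Box\beta\ge\frac u{12\tau}\beta$ in the barrier sense.
\item $\int_Me^{u/6}\,d\nu_\tau\le C$ for all $\tau>0$.
\item For any two base points and all sufficiently negative $t$, the two centers at time $t$ are at distance at most $C\sqrt{|t|}$.
\end{enumerate}
\end{Lemma}
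\begin{proof}
By \eqref{ell} we have $\Box e^{u/6}\ge\frac{u-4}{12\tau}e^{u/6}$, which gives (1). It also gives $\Box(\tau e^{u/6})\ge-C$. So $\tau e^{u/6}+C(T-\tau)$ is a nonnegative supersolution for $0<\tau\le T$, and it dominates the heat evolution of its values at $\tau=T$. Evaluating at $x$ and letting $\tau\to0$ proves (2).

By (2), there is a constant $A$ such that $\nu_\tau(\{u\le A\})\ge\frac34$. The $W_1$-distance between two conjugate heat kernel measures stays bounded as $t\to-\infty$ (see \cite[\S2]{Bam20} and \cite[Lemma 2.2]{CMZ21}). Hence the two sets $\{u\le A\}$ stay at bounded distance from each other, and (3) follows from \eqref{sublevel}.
\end{proof}

Let $L(y,t)\in(0,\infty]$ be the length of the shortest nonconstant geodesic loop of $g(t)$ based at $y$. Loops are parametrized by $[0,1]$, and $K$ denotes the initial velocity of a loop.

Suppose that $R(\cdot,t)\le\epsilon r^{-2}$ on $B_t(y,2r)$ with $\epsilon\le1$, and consider a geodesic loop at $(y,t)$ with $|K|\le r/10$. It extends to a smooth family of loops based at nearby points and times, and at $(y,t)$ we have
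\begin{equation}\label{Kest}
|\nabla^2K|+|\partial_tK|+r|\partial_t\nabla K|\le C\epsilon r^{-2}|K|.
\end{equation}
Indeed, Shi's estimates and the monotonicity of $R$ give $|\nabla^j{\Rm}|\le C_j\epsilon r^{-2-j}$ near the loop. On a local cover, $K(z)=\exp_z^{-1}(\gamma z)$, where $\gamma$ is an isometry of every $g(t)$. Differentiate the equation of the geodesic from $z$ to $\gamma z$ twice in $z$, once in $t$, or once in each. Since $\gamma$ maps geodesics to geodesics, in each case we get a Jacobi equation with zero boundary values. The three inhomogeneous terms are bounded by constant multiples of
\[
|K||{\Rm}|+|K|^2|\nabla{\Rm}|,\qquad|K|^2|\nabla{\Ric}|,\qquad|K||\nabla{\Rm}|+|K|^2|\nabla^2{\Rm}|,
\]
respectively. This gives \eqref{Kest}.

We shall use the three-dimensional case of the fibration theorem of Fukaya and Cheeger--Fukaya--Gromov \cite{Fuk90,CFG92}. Let $(M_i^3,y_i)$ be complete and oriented, with curvature and its derivatives bounded independently of $i$ on each ball of fixed radius about $y_i$. Suppose that the sequence collapses to a noncompact space $X$. Then $X$ is a one-manifold, possibly with boundary, or a two-orbifold whose singular points are cone points. Over each compact domain in the interior of $X$, and for $i$ large, there is a Gromov--Hausdorff approximation from a domain of $M_i$ with the following properties.
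\begin{itemize}
\item If $\dim X=1$, it is a torus bundle.
\item If $\dim X=2$, it is a Seifert fibration whose exceptional fibers lie over the cone points, and the lengths of the fibers tend to zero. Away from its boundary, the universal cover of the preimage of a small disc has injectivity radius bounded below independently of $i$.
\end{itemize}

Our first observation is that only one kind of collapse can occur in $M$.

\begin{Proposition}\label{thin}
For all $\eta>0$ and $D\ge1$ there is $\varepsilon>0$ with the following property. Suppose that $L(y,t)\le\varepsilon r$ and
\begin{equation}\label{hyp}
R(\cdot,t)\le3r^{-2}\big(1+d_t(y,\cdot)/r\big)^2\quad\text{ on }\quad B_t(y,r/\varepsilon).
\end{equation}
Then at each point of $Q=B_t(y,Dr)\times[t-Dr^2,t]$ the shortest loop is unique up to orientation. These loops can be oriented so that $K$ is smooth on $Q$. For either of the two choices,
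\[
r^2R+\left|\frac L{L(y,t)}-1\right|+\frac{r|\nabla K|}L\le\eta\quad\text{ on }\quad Q.
\]
Moreover, $(M,L(y,t)^{-2}g(t),y)$ is $\eta$-close to $\RR^2\times(\RR/\mathbb Z)$ in the pointed smooth topology.
\end{Proposition}
\begin{proof}
Suppose not. After rescaling so that $r=1$ and $t=0$, we obtain flows $g_i$ and points $y_i$ for which the conclusion fails, with $L_i:=L(y_i,0)\to0$. For each $D'$, the curvature and its derivatives are bounded on $B_0(y_i,D')\times(-\infty,0]$ independently of large $i$. A subsequence of $(M,g_i(0),y_i)$ collapses to a noncompact space $X$ of nonnegative curvature.

\medskip\noindent\emph{Step 1: $X$ has no cone points.}
A small disc around a cone point of order $k\ge2$ is the image of a fibered solid torus $S_i$, whose core has length tending to zero. A very short closed curve meeting $\partial S_i$ lies over a disc free of cone points. It is therefore homotopic to a multiple of the regular fiber, whose class in $\pi_1(S_i)=\mathbb Z$ is $k$ times that of the core. So a shortest curve in $S_i$ freely homotopic to the core avoids $\partial S_i$. It is a closed geodesic, which is impossible.

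\medskip\noindent\emph{Step 2: $X$ is two-dimensional and has quadratic area growth.}
Otherwise the asymptotic cone of $X$ is a ray or a line. Let $\sigma_i$ be a $g_i(0)$-ray from $y_i$, and let $b_i$ be its Busemann function, with $b_i(\sigma_i(s))=s$. The function $b_i$ is convex and $1$-Lipschitz. Pass to limits $\sigma$ and $b$ on $X$.

For large $s$, the component $\Gamma_s$ through $\sigma(s)$ of the distance sphere about $\sigma(0)$ is a point or a circle of diameter $o(s)$. The region between $\Gamma_s$ and $\Gamma_{3s}$ is an interval or an annulus. Fix such an $s$, so that $b<2s$ on $\Gamma_s$ and $b>2s$ on $\Gamma_{3s}$. Then for large $i$, $M$ contains a domain $T^2\times[0,1]$ with $b_i<2s$ on the boundary torus $T_0$ and $b_i>2s$ on the boundary torus $T_1$.

Let $\Omega_0\subset M\cong\RR^3$ be the compact domain bounded by $T_0$. A Busemann function has no interior maximum, so $b_i<2s$ on $\Omega_0$. Hence $T^2\times(0,1]$ lies outside $\Omega_0$, and $\Omega_1=\Omega_0\cup(T^2\times[0,1])$ is a compact domain bounded by $T_1$. The totally convex set $Z=\{b_i\le2s\}$ is connected and misses $T_1$, so
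\[
\Omega_0\subset Z\subset\Omega_1.
\]
In particular $Z$ is compact. It is simply connected, for otherwise curve shortening in $Z$ would produce a closed geodesic. The homotopy equivalence $\Omega_0\to\Omega_1$ factors through $Z$, so $\Omega_0$ is simply connected. But a compact orientable three-manifold bounded by a torus has positive first Betti number. This is a contradiction.

\medskip\noindent\emph{Step 3: the covers converge to a flat manifold.}
By Steps 1 and 2, $X$ is a smooth surface homeomorphic to $\RR^2$. So there are solid tori $U_i\supset B_0(y_i,D_i)$, with $D_i\to\infty$, which fiber over discs in $X$. Their universal covers $(\tilde U_i,g_i(t),\tilde y_i)$ are noncollapsed. They subconverge smoothly to a complete ancient flow $\tilde X$ with nonnegative curvature. The deck groups converge to a closed group $G$ of isometries, with $\tilde X/G=X$ at time $0$.

The deck groups are infinite cyclic and contain nontrivial elements with displacement tending to zero. Hence $G$ is noncompact and has positive dimension. A complete manifold of nonnegative curvature without lines has compact isometry group \cite{CG72}, so $\tilde X=\Sigma\times\RR$ at time $0$.

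Suppose that $\Sigma$ is not flat. Then $G$ preserves the splitting and $\Sigma$ has compact isometry group, so $G$ acts cocompactly on the factor $\RR$. Consequently a ball of radius $s$ in $X$ lies within bounded distance of the image of a ball of radius $s+C$ in $\Sigma$. By Step 2, the asymptotic cone of $\Sigma$ is two-dimensional, and $\tilde X$ has Euclidean volume growth. Perelman's local estimate \cite[Corollary 11.6]{Per02}, applied to arbitrarily large balls, shows that such an ancient flow with nonnegative curvature operator is flat. So $\tilde X$ is flat in any case.

A Killing field in the Lie algebra of $G$ lifts to $\RR^3$. If it were a rotation, or a screw motion with nonzero angle, then $X$ would have boundary or subquadratic area growth. So it is parallel. As $\dim X=2$, the Lie algebra of $G$ is spanned by one parallel unit field $E$. Since $X$ has no singular points and $G$ preserves the orientation, $G$ acts freely.

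\medskip\noindent\emph{Step 4: the loops.}
Short geodesic loops correspond to nontrivial deck transformations with small displacement. Let $\gamma_i$ be any nontrivial deck transformations whose displacement tends to zero at points within bounded distance of $\tilde y_i$. Since $G$ acts freely, $\gamma_i$ converges to the identity. Put
\[
K_i(z)=\exp_z^{-1}(\gamma_iz),\qquad m_i=(|K_i|+|\nabla K_i|)(\tilde y_i,0).
\]
By \eqref{Kest}, $K_i/m_i$ subconverges in $C^1_{\rm loc}$ to a nonzero time-independent field. The flow of this field is the limit of $\gamma_i^{\lfloor s/m_i\rfloor}$, so it lies in $G$. Hence the limit is $\pm E$.

Apply this to the $\gamma_i$ which realizes $L_i$. The field $K_i$ descends to $U_i$, because the deck group is abelian, and $K_i/L_i\to\pm E$ in $C^1_{\rm loc}$. Now let $\gamma_i'$ have displacement $O(L_i)$ at some point of $Q$. By the previous paragraph its field is $(a+o(1))K_i$ for some $a\in\RR$. If $j$ is an integer nearest to $a$, then $\gamma_i^{-j}\gamma_i'$ moves $\tilde y_i$ by at most $(\frac12+o(1))L_i$. So $\gamma_i'=\gamma_i^j$. Thus the shortest loops on $Q$ are those of $\gamma_i^{\pm1}$, and all the conclusions hold for large $i$. This is a contradiction.
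\end{proof}

Fix a base point, and put
\[
\rho(y,\tau)=\sqrt{\frac\tau{u(y,\tau)}},\qquad\lambda(\tau)=L(p_\tau,\tau),\qquad\Theta(\tau)=\frac{\sqrt\tau}{\lambda(\tau)}.
\]
By \eqref{ell} and the Lipschitz bound for $\sqrt u$, condition \eqref{hyp} holds at every point $(y,\tau)$ with $r=\rho(y,\tau)$. So Proposition \ref{thin} applies wherever $L\le\varepsilon\rho$. The next lemma improves its qualitative conclusion to a rate.

\begin{Lemma}\label{improve}
For every $N\ge1$ there are constants $\Theta_N$ and $C_N$ with the following property. If $\Theta=\Theta(\tau)\ge\Theta_N$ for some $\tau$, then $\lambda(\tau')$ has a limit $\lambda_\infty\in(0,\infty)$ as $\tau'\to\infty$, and at time $\tau$ we have
\begin{align}
\tau R&\le C_N\Theta^{-N}e^{u/6}&&\text{ on }M,\label{Rdecay}\\
|L/\lambda_\infty-1|+\Theta|\nabla K|&\le C_N\Theta^{-N}&&\text{ on }\{u\le10\}.\label{Ldecay}
\end{align}
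\end{Lemma}
\begin{proof}
If $\Theta(\tau)$ is large, then Proposition \ref{thin} and \eqref{sublevel} give $\lambda(\tau')\le2^{1/6}\lambda(\tau)$ for $\tau'\in[\tau,2\tau]$. By iteration,
\begin{equation}\label{growth}
\Theta(\tau')\ge\tfrac12(\tau'/\tau)^{1/3}\Theta(\tau)\quad\text{ for all }\quad\tau'\ge\tau.
\end{equation}

Put $B=12N$. We claim that, whenever $\Theta=\Theta(\tau)$ is large,
\begin{equation}\label{small}
R\le\frac u{24\tau}\quad\text{ on }\quad\{u(\cdot,\tau)\le B\log\Theta\}.
\end{equation}
Let $\eta\le\frac1{24}$ be small, and let $\varepsilon$ be given by Proposition \ref{thin} with $D=1$. Join $p_\tau$ to a point of the set in \eqref{small} by a minimizing geodesic. This geodesic has length at most $C\sqrt{\tau B\log\Theta}$, and $u\le CB\log\Theta$ along it. As long as $L\le\varepsilon\rho$, we have $|\nabla\log L|\le\eta/\rho$. Hence $L\le\lambda\Theta^{CB\eta}\le\lambda\Theta^{1/2}$, if $\eta$ is chosen small in terms of $B$. This in turn gives
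\[
L/\rho\le\Theta^{-1/2}\sqrt{CB\log\Theta}<\varepsilon/2.
\]
By continuity, $L\le\varepsilon\rho$ on the whole geodesic, and \eqref{small} follows.

Now consider $R/\beta$ on $M\times[\tau,\infty)$. Since $R\le3u/\tau'$ at time $\tau'$, this function attains its maximum $m>0$ at some point $(y,\tau')$. At that point, Lemma \ref{barrier} gives
\[
R^2\ge\Box R\ge\frac u{12\tau'}m\beta=\frac u{12\tau'}R.
\]
By \eqref{small} and \eqref{growth}, this forces $u(y,\tau')\ge B\log(\Theta/2)$. Therefore
\[
m\le3(\tau')^{-2/3}ue^{-u/6}\big|_{(y,\tau')}\le C\tau^{-2/3}(\Theta/2)^{-B/12},
\]
which proves \eqref{Rdecay}.

Let $Q(\tau)=B_\tau(p_\tau,C\sqrt\tau)\times[\tau,2\tau]$, with $C$ so large that $Q(\tau)$ contains every point with $u\le10$ in this time interval. By \eqref{Rdecay} and the monotonicity of $R$, we may apply \eqref{Kest} on $Q(\tau)$ with $r=\sqrt\tau$ and $\epsilon=C_N\Theta^{-N}$. So the oscillation of $|\nabla K|$ on $Q(\tau)$ is at most
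\[
C_N\Theta^{-N}\lambda/\sqrt\tau=C_N\Theta^{-N-1}.
\]
Orient the loops consistently along the chain $Q(2^j\tau)$, $j\ge0$. Proposition \ref{thin} and \eqref{growth} show that $|\nabla K|\le C/\Theta(2^j\tau)\to0$ on $Q(2^j\tau)$. Summing the oscillations and using \eqref{growth}, we obtain $|\nabla K|\le C_N\Theta^{-N-1}$ on $Q(\tau)$.

It follows that the oscillation of $\log L=\log|K|$ on $Q(\tau)$ is at most $C_N\Theta^{-N}$. Summing once more shows that $\lambda_\infty$ exists, and proves \eqref{Ldecay}.
\end{proof}

It is essential that these estimates begin at a scale which is independent of the base point.

\begin{Proposition}\label{flat}
Suppose that the flow is not $\kappa$-noncollapsed for any $\kappa>0$. Then there are positive constants $L_\infty$, $\tau_0$, and $C_N$ for each $N\ge1$, such that for every base point,
\begin{align}
R&\le C_N\tau^{-N}e^{u/6}&&\text{ on $M$, for }\tau>0,\label{Rflat}\\
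|L-L_\infty|+|\nabla K|&\le C_N\tau^{-N}&&\text{ on $\{u\le10\}$, for }\tau\ge\tau_0.\label{Lflat}
\end{align}
\end{Proposition}
\begin{proof}
Increase $\Theta_1$ so that \eqref{Ldecay} implies $\lambda(\tau)\le2\lambda_\infty$.

Consider first the base point $(p,0)$, and suppose that $\Theta(\tau)<\Theta_1$ for all $\tau$. The curvature is at most $C/\tau$ on $B_\tau(p_\tau,\sqrt\tau)$, so this ball has volume at least $c\tau^{3/2}$. By Lemma \ref{barrier}(3), the reduced distance from any other base point is at most $C$ on this ball when $\tau$ is large. By monotonicity, all reduced volumes at all base points then have a common positive lower bound. By \cite[\S7.3]{Per02}, the flow is $\kappa$-noncollapsed, contrary to our assumption. (This argument is also in \cite{Yok09}.)

Hence Lemma \ref{improve} applies to $(p,0)$. Call the resulting limit $L_\infty$. By Lemma \ref{barrier}(3) and Proposition \ref{thin}, we have $\lambda(\tau)\to L_\infty$ for every base point.

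Next, there is a constant $\Theta_*$ such that $\Theta(\tau)\ge\Theta_*$ implies $\Theta\ge\Theta_1$ on $[\tau/2,\tau]$. Otherwise we could rescale a sequence of counterexamples at the later of the two times. There the injectivity radius at the center is bounded below, so we would get a smooth noncollapsed limit flow. This contradicts $\Theta(\tau)\to\infty$ along the sequence.

Put $\tau_0=(2L_\infty\Theta_*)^2$. If $\tau\ge\tau_0$ and $\Theta(\tau)\ge\Theta_1$, then
\begin{equation}\label{Theta}
\Theta(\tau)\ge\frac{\sqrt\tau}{2L_\infty}\ge\Theta_*,
\end{equation}
and so $\Theta\ge\Theta_1$ on $[\tau/2,\tau]$. For each base point we have $\Theta(\tau)\ge\Theta_1$ when $\tau$ is large. By downward induction, \eqref{Theta} holds for all $\tau\ge\tau_0$. The proposition now follows from Lemma \ref{improve}. For bounded $\tau$, we use $R\le1$ and the case $N=1$, and enlarge $C_N$.
\end{proof}

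From now on we assume that the flow is not $\kappa$-noncollapsed for any $\kappa>0$. We enlarge $\tau_0$ whenever necessary. Consider the equation
\begin{equation}\label{veq}
\partial_tV=\Delta V+\Ric(V).
\end{equation}
Its solutions satisfy $\Box|V|^2=-2|\nabla V|^2$. The tensor $h=\mathcal L_Vg$ solves the Lichnerowicz heat equation (see \cite{Bre20}), and
\begin{equation}\label{bianchi}
\partial_tV=\dv h-\tfrac12\nabla\tr h.
\end{equation}

\begin{Proposition}\label{field}
There is a solution $V$ of \eqref{veq} on $M\times(-\infty,0]$ with $|V|\le1$ and $|\nabla V|\le C$ which has the following property. For every base point and every $\tau\ge\tau_0$, one of the two orientations of the shortest loops satisfies
\begin{equation}\label{VK}
|V-K/L_\infty|\le C\tau^{-2}\quad\text{ on }\quad\{u(\cdot,\tau)\le10\}.
\end{equation}
\end{Proposition}
\begin{proof}
Let $r(\tau)=D_1\sqrt{\tau\log\tau}$. By \eqref{sublevel}, we may choose $D_1$ so that
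\[
\{u(\cdot,\tau')\le18\log\tau'\}\subset B_\tau(p_\tau,r(\tau))\quad\text{ for all }\quad\tau'\in[\tau,2\tau].
\]
On a ball about $p_\tau$ whose radius is a fixed multiple of $r(\tau)$, we have $u\le C\log\tau$. By \eqref{Rflat}, the curvature there is $O(\tau^{-N})$ for every $N$. So Proposition \ref{thin} applies at $p_\tau$ with $r=r(\tau)$ and $D=10$. Together with \eqref{Kest} and \eqref{Lflat}, it shows that for $\tau\ge\tau_0$ the field $K$ is smooth on $B_\tau(p_\tau,10r(\tau))\times[\tau,2\tau]$ and satisfies
\begin{equation}\label{source}
|L-L_\infty|+|(\partial_t-\Delta-\Ric)K|\le C\tau^{-4}.
\end{equation}
The ball $B_{2\tau}(p_{2\tau},r(2\tau))$ is connected and is contained in $B_\tau(p_\tau,10r(\tau))$. We can therefore match the orientations from one dyadic interval to the next. This makes $K$ smooth on $\{\tau\ge\tau_0,\ u\le18\log\tau\}$.

Use the base point $(p,0)$, and let $T$ be large. Let $0\le\chi\le1$ be supported in $B_T(p_T,10r(T))$ and equal to $1$ on $B_T(p_T,5r(T))$. Let $V^T$ be the bounded solution of \eqref{veq} on $[-T,0]$ with initial value $\chi K/L_\infty$. The maximum principle gives $|V^T|\le1+CT^{-4}$. By interior estimates, a sequence $V^{T_i}$ with $T_i\to\infty$ converges smoothly to an ancient solution $V$ with $|V|\le1$ and $|\nabla V|\le C$.

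Now fix any base point $(x,t_0)$ and any $\tau_1\ge\tau_0$. For $T$ large, consider the compact set
\[
\mathcal U=\{\tau_1\le\tau\le T+t_0,\ u\le18\log\tau\}.
\]
By Lemma \ref{barrier}(3), its earliest time slice lies in a ball on which $\chi=1$. So we may orient the loops on $\mathcal U$ in such a way that $W=V^T-K/L_\infty$ vanishes on this slice. On $\mathcal U$ we have $|W|\le3$. Where $W\ne0$, \eqref{source} gives $\Box|W|\le C\tau^{-4}$.

Let $m$ be the maximum of $|W|/\beta$ on $\mathcal U$, and suppose that $m>\tau_1^{-5/3}$. Then $m\beta\ge\tau^{-2}e^{u/6}$ on $\mathcal U$. Where $u=18\log\tau$ this exceeds $3$, so the maximum is not attained on the parabolic boundary. At a maximum point, Lemma \ref{barrier} gives
\[
C\tau^{-4}\ge\Box|W|\ge\frac u{12\tau}m\beta\ge\frac1{12}\tau^{-3}.
\]
This is false if $\tau_0$ is large. Hence $|W|\le\tau_1^{-2}e^{u/6}$ at $\tau=\tau_1$. Letting $T=T_i\to\infty$ proves \eqref{VK}.
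\end{proof}

For fixed $t$, let $\phi^t_s$ denote the flow of the vector field $V(\cdot,t)$. The next lemma says that its orbits almost close up where the curvature is small.

\begin{Lemma}\label{closed}
There is $\delta_1>0$ such that, if $R(y,t_0)\le\delta_1$, then for all $t\le t_0-\tau_0$ we have
\begin{equation}\label{return}
R(y,t)+d_t\big(y,\phi^t_{L_\infty}(y)\big)\le C(t_0-t)^{-2}.
\end{equation}
\end{Lemma}
\begin{proof}
Take $(y,t_0)$ as the base point. As long as $\ell(y,\cdot)\le1$ on $(0,\tau]$, \eqref{Rflat} and the monotonicity of $R$ give $R(y,t_0-s)\le\min\{\delta_1,Cs^{-2}\}$ for $s\le\tau$. Testing with the constant curve, we get
\[
\ell(y,\tau)\le\frac12\int_0^\tau R(y,t_0-s)\,ds\le\sqrt{C\delta_1}<1
\]
if $\delta_1$ is small. So $\ell(y,\tau)\le1$ for all $\tau$, and the bound for $R$ follows.

For $\tau\ge\tau_0$, the ball $B_\tau(y,4L_\infty)$ lies in $\{u\le10\}$. Let $c:[0,1]\to M$ be the shortest loop at $y$, oriented as in \eqref{VK}. Its velocity is parallel along $c$ and equals $K$ at the initial point. By \eqref{Lflat} and \eqref{VK}, we have $|c'-L_\infty V(c)|\le C\tau^{-2}$. Since $|\nabla V|\le C$, Gronwall's inequality shows that $\phi^t_{L_\infty}(y)$ is within $C\tau^{-2}$ of $c(1)=y$.
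\end{proof}

Let $h=\mathcal L_Vg$, which is bounded. Write $\Rm(h,h)=R_{ikjl}h_{ij}h_{kl}$, with the sign for which $\Rm(g,g)=R$. Anderson and Chow \cite{AC05} proved that in dimension three, $R\cdot\Rm(h,h)\le|{\Ric}|^2|h|^2$ whenever $R>0$. So where $h\ne0$,
\begin{equation}\label{AC}
\Box|h|=\frac{2\Rm(h,h)-|\nabla h|^2+|\nabla|h||^2}{|h|}\le\frac{2|{\Ric}|^2}R|h|.
\end{equation}
The scalar curvature solves the corresponding equation. It decays very fast in the collapsed region, so it is not clear in advance that $|h|/R$ is bounded.

\begin{Lemma}\label{ratio}
There is $\delta>0$ such that
\[
\sup_{M\times(-\infty,0]}\frac{|h|}R=\sup_{\{R\ge\delta\}}\frac{|h|}R<\infty.
\]
\end{Lemma}
\begin{proof}
By \eqref{Rflat} and Lemma \ref{barrier}(2), we have $\int_MR\,d\nu_\tau\le C\tau^{-2}$ for every base point. So we can choose $\delta\in(0,\sup R)$ such that, for every base point,
\begin{equation}\label{kato}
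\int_0^\infty\!\!\int_M\min\{R,\delta\}\,d\nu_\tau\,d\tau\le2\sqrt{C\delta}\le\frac12.
\end{equation}
Let $\Lambda=\sup_{\{R\ge\delta\}}|h|/R<\infty$ and $w=(|h|-\Lambda R)_+$. Then $w$ is bounded and vanishes on $\{R\ge\delta\}$. By \eqref{AC} and $2|{\Ric}|^2\le R^2$, it satisfies $\Box w\le\min\{R,\delta\}\,w$ in the weak sense. Duhamel's formula and \eqref{kato} give, for every base point and every $T>0$,
\[
w(x,t_0)\le\int_M|h|\,d\nu_T+\frac12\sup w.
\]
Since $\Box|V|^2=-2|\nabla V|^2$ and $|V|\le1$, we have $\int_0^\infty\!\int_M|\nabla V|^2\,d\nu_\tau\,d\tau\le\frac12$. So the first term on the right tends to zero along a sequence $T\to\infty$. Hence $\sup w\le\frac12\sup w$, and $w\equiv0$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
If the flow is $\kappa$-noncollapsed, then it is the Bryant soliton by \cite{Bre20}. Otherwise, Propositions \ref{thin} and \ref{flat} give the convergence to $\RR^2\times(\RR/L_\infty\mathbb Z)$. This convergence also shows that (1) and (2) exclude each other. Let $V$ be given by Proposition \ref{field}. It is nonzero by \eqref{VK}.

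Suppose that $\Lambda=\sup|h|/R>0$. By Lemma \ref{ratio}, there are points $(x_i,t_i)$ with $R\ge\delta$ at which $|h|/R\to\Lambda$. The curvature is bounded above and the injectivity radius is bounded below. So a subsequence of $(M,g(t_i+t),V,x_i)$ converges to a complete noncompact ancient flow $(M',g'(t))_{t\le0}$ with a bounded solution $V'$ of \eqref{veq}. The limit has bounded nonnegative curvature and is not flat, so $R'>0$ everywhere. The tensor $h'=\mathcal L_{V'}g'$ satisfies $|h'|\le\Lambda R'$, with equality at a point of the time slice $t=0$.

By the strong maximum principle, $|h'|\equiv\Lambda R'$, and equality holds in \eqref{AC}. Thus $h'/|h'|$ is parallel and $R'\Rm(h',h')=|{\Ric'}|^2|h'|^2$.

If $g'(t)$ were locally irreducible, then $h'$ would be a multiple of $g'$. The last identity would then make $g'(t)$ Einstein, which is impossible because $M'$ is noncompact and $R'>0$. So $g'(t)$ is locally a product $\Sigma\times\RR$, and $h'=a\,g_\Sigma+b\,ds^2$. The identity now reads $a^2=a^2+b^2/2$, so $b=0$. Together with $|h'|=\Lambda R'$, this gives
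\[
\mathcal L_{V'}g'=c\,\Ric',\qquad c=\pm\sqrt2\,\Lambda\ne0.
\]

By \eqref{bianchi} and the contracted Bianchi identity, $V'$ is independent of time. If $\phi_s$ denotes its flow, we obtain
\[
g'(t)=\phi_{-2t/c}^*\,g'(0).
\]
By \eqref{ell} applied to $g'$, there is a point $(y,t_0)$ with $R'(y,t_0)<\delta_1$. Estimate \eqref{return} passes to the limit at this point. Put $y_t=\phi_{-2t/c}(y)$. Then \eqref{return} says that, as $t\to-\infty$,
\[
R'(y_t,0)\to0,\qquad d'_0\big(y_t,\,y_{t-cL_\infty/2}\big)=O(|t|^{-2}).
\]
The second estimate is summable, so the points $y_{-j|c|L_\infty/2}$ converge in $(M',g'(0))$ as $j\to\infty$. By the first estimate, $R'(\cdot,0)$ vanishes at their limit. This contradicts $R'>0$.

Hence $h\equiv0$. By \eqref{bianchi}, $V$ is independent of time, and it is a Killing field of every $g(t)$. Let $\phi_s$ now denote the flow of $V$. Choose $t_0$ such that the open set $\{R(\cdot,t_0)<\delta_1\}$ is nonempty. For $y$ in this set, \eqref{return} gives
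\[
d_{t_0}(y,\phi_{L_\infty}(y))\le d_t(y,\phi_{L_\infty}(y))\to0\quad\text{ as }\quad t\to-\infty.
\]
So the isometry $\phi_{L_\infty}$ fixes an open set, and it is the identity. The proof is complete.
\end{proof}

\section{Applications to Volume Growth and Steady Solitons}

We first remove the curvature assumption.

\begin{proof}[Proof of Corollary \ref{all}]
By \cite{Che09}, the flow has nonnegative sectional curvature. If the sectional curvature is positive everywhere, then Theorem \ref{main} applies. Otherwise, Hamilton's strong maximum principle \cite{Ham86} shows that the universal cover splits off a static line at all sufficiently early times. By uniqueness of flows with bounded curvature \cite{CZ06}, it splits at all times. The unit vector field along the line is the required Killing field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vol}]
Fix $t$. The quotient of $(M,g(t))$ by the circle action is a two-dimensional Alexandrov space of nonnegative curvature, so its balls of radius $r$ have area at most $\pi r^2$. The union of the principal orbits has full measure, and on it the quotient map is a Riemannian submersion. The fibers have length at most $L_\infty$, because $|V|\le1$. The ball $B_t(o,r)$ is mapped into a ball of radius $r$, and the coarea formula gives the estimate.
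\end{proof}

Finally, we specialize to solitons. The following conclusions are known from \cite{CMZ21,Lai25}. The proof given here uses no information about the edges of the soliton, and it does not need the scalar curvature to attain its maximum.

\begin{Corollary}
Let $(M^3,g,f)$ be a complete steady gradient Ricci soliton with positive sectional curvature. Then there is a nontrivial isometric circle action which preserves $f$. For each $o\in M$ there is a constant $C$ such that $C^{-1}r^2\le|B(o,r)|\le Cr^2$ for all large $r$.
\end{Corollary}
\begin{proof}
The soliton is noncompact. Since $R+|\nabla f|^2$ is constant, it has bounded curvature, so Theorem \ref{main} applies to its canonical flow. The assertions are classical for the Bryant soliton, so we may assume that case (2) holds.

From $\Ric=\nabla^2f$ we get $\nabla^2(Vf)=\mathcal L_V\Ric=0$. A positively curved manifold has no nonzero parallel vector field, so $Vf$ is constant. This constant is zero because the orbits of $V$ are closed. The upper volume bound is Theorem \ref{vol}. The lower bound is \cite[Corollary 1.7]{CMM16}, which states that a three-dimensional steady gradient soliton with $\liminf_{r\to\infty}r^{-2}|B(o,r)|=0$ is flat or is a quotient of the product of the cigar with a line.
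\end{proof}

\end{document}
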